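\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fF}{\mathfrak F}
\newcommand{\Xn}{X^{[n]}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\git}{/\!\!/}

\begin{document}
\title[Quantum monodromy of Hilbert schemes]
{Quantum monodromy and derived autoequivalences\\
of the Hilbert schemes of points on surfaces}
\author{Claude}
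\date{Autonomous unpublished manuscript}

\begin{abstract}
Using Mellin-Barnes integrals, a rigidity property of Fourier-Mukai kernels
and deformation to the normal cone, we prove that for every smooth projective
surface, the monodromy of the quantum differential equation attached to the
Hilbert-Chow map is induced by autoequivalences of the derived category of the
Hilbert scheme. We also prove the Fourier-Mukai form of Ruan's conjecture for
these Hilbert schemes.
\end{abstract}

\maketitle

\section{\bf Introduction}

Ruan's conjecture \cite{Ru} predicts that the cohomology ring of the Hilbert
scheme of points on a surface becomes the orbifold cohomology ring of the
symmetric product, once it is corrected by the Gromov-Witten invariants of the
curves contracted by the Hilbert-Chow map and the degree variable $q$ is set
to $-1$. Edidin, Li and Qin \cite{ELQ} tested this on $(\PP^2)^{[3]}$. The
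$2$-point invariants were later computed for $\C^2$ in \cite{OP1} and for simply
connected surfaces in \cite{L-L}. The conjecture was proved for simply
connected surfaces in \cite{L-Q}, and recently for all projective surfaces in
\cite{Ne3}.

The generating series in these works are rational functions of $q$ with poles
at roots of unity. Ruan's conjecture accounts for their values at $q=-1$, but it
says nothing about the poles. The expected explanation comes from mirror
symmetry. According to a proposal of Kontsevich (see \cite{Hor}), made precise
by Iritani \cite{Ir1, Ir2}, the Gamma class attaches a solution of the quantum
differential equation to every complex of coherent sheaves, and the analytic
continuation of these solutions should be induced by equivalences of derived
categories. In this paper we construct the required equivalences and prove this
prediction for the Hilbert-Chow map of every smooth projective surface and every
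number of points.

We need some notation. Let $X$ be a connected smooth complex projective surface,
let $n\ge 2$, and let $\rho: \Xn\to X^{(n)}$ be the Hilbert-Chow map. Cohomology
is taken with $\C$-coefficients. Put $D=c_1(\cO_X^{[n]})$, and let $\beta_n$ be
the class of a contracted curve with $D\cdot\beta_n=1$. Define operators $W_d$
on $H^*(\Xn)$ by $(W_d\alpha_1,\alpha_2)=\langle\alpha_1,\alpha_2
\rangle_{0,d\beta_n}$, where $(\,,)$ is the Poincar\'e pairing. The quantum
differential equation of $\rho$ is
\begin{equation}\label{qde}
q\frac{ds}{dq}+M(q)\,s=0,\qquad M(q)=D+\sum_{d\ge1}d\,q^d\,W_d .
\end{equation}
Let $\fF_n$ be the set of reduced fractions $a/b$ with $0<a<b\le n$. The
operator $M(q)$ is rational, and its poles lie among the points
\[
q_{a/b}=-e^{2\pi\ii a/b},\qquad a/b\in\fF_n
\]
(see Lemma~\ref{rational}). Let $L(q)=(1+O(q))\,q^{-D}$ be the fundamental
solution of \eqref{qde} on the unit disc slit along the negative real axis, with
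$|\operatorname{Im}\log q|<\pi$. For $E\in D^b(\Xn)$, Iritani's solution is
\begin{equation}\label{sE}
s(E)=L(q)\big(\hG\cdot\Ch(E)\big).
\end{equation}
Here $\Ch=\sum_k(2\pi\ii)^k\operatorname{ch}_k$, and
$\hG=\prod\Gamma(1+\delta)$, the product being over the Chern roots $\delta$ of
the tangent bundle of $\Xn$. Let $\gamma_{a/b}$ be the loop which starts at a
small positive $q$, runs inside the slit disc towards $q_{a/b}$, circles it once
counterclockwise, and returns. An autoequivalence is {\it standard} if it is
composed of shifts, automorphisms and twists by line bundles.

\begin{theorem}\label{thm_main}
Let $X$ be a connected smooth projective surface and $n\ge2$. There are
autoequivalences $\Phi_{a/b}$ of $D^b(\Xn)$, $a/b\in\fF_n$, with the following
properties.
\begin{enumerate}
\item[{\rm (i)}] For every $E$, the analytic continuation of $s(E)$ along
$\gamma_{a/b}$ is $s(\Phi_{a/b}E)$.
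\item[{\rm (ii)}] The kernel of $\Phi_{a/b}$ is supported on
$\Xn\times_{X^{(n)}}\Xn$, and $\Phi_{a/b}$ is the identity over the open set of
cycles all of whose multiplicities are less than $b$.
\item[{\rm (iii)}] The group generated by the $\Phi_{a/b}$ contains no standard
autoequivalence other than the identity, and the $\Phi_{a/b}$ form a $\Z$-basis
of its abelianization.
\end{enumerate}
\end{theorem}

A small loop around $q=0$ sends $s(E)$ to $s(E\otimes\cO(-D))$. This loop and
the $\gamma_{a/b}$ freely generate the fundamental group. So the whole monodromy
representation of \eqref{qde} lifts to a homomorphism
\[
\pi_1\big(\C^*-\{q_{a/b}\,|\,a/b\in\fF_n\}\big)\longrightarrow
\operatorname{Aut}D^b(\Xn),
\]
and the lattice of the solutions $s(E)$ is invariant under monodromy. The number
of independent autoequivalences in (iii) is asymptotic to $3n^2/\pi^2$.

Our second theorem describes the solutions at Ruan's point $q=-1$. Let
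$\Psi: D^b(\Xn)\to D^b([X^n/S_n])$ be the equivalence of \cite{BKR, Hai}, given
by pulling back to the isospectral Hilbert scheme and pushing forward to $X^n$.
Let $\mu=(\mu_1,\ldots,\mu_\ell)$ be a partition of $n$. A permutation $g_\mu$
of cycle type $\mu$ has fixed locus $X^\ell\subset X^n$, and we denote the order
of its centralizer by $\mathfrak z(\mu)$. The components of the orbifold Chern
character and of the orbifold Gamma class on $X^\ell$ are
\[
\Ch_\mu(F)=\sum_\zeta\zeta\,\Ch(F_\zeta),\qquad
\hG_\mu=\prod_{j=1}^{\ell}\prod_{k=1}^{\mu_j}
\Gamma\Big(\frac k{\mu_j}+\delta_j'\Big)\Gamma\Big(\frac k{\mu_j}+\delta_j''\Big).
\]
Here $F_\zeta$ is the part of the derived restriction $F|_{X^\ell}$ on which
$g_\mu$ acts by $\zeta$, and $\delta_j',\delta_j''$ are the Chern roots of the
$j$-th factor. Let $N_\mu\subset\Xn\times X^\ell$ be the closure of the set of
$(\xi,x_1,\ldots,x_\ell)$ with distinct $x_j$ and $\rho(\xi)=\sum\mu_jx_j$. It
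defines a map $N_{\mu*}: H^*(X^\ell)\to H^*(\Xn)$.

\begin{theorem}\label{thm_ruan}
Let $X$ be a smooth projective surface and $E\in D^b(\Xn)$. At $\log q=-\pi\ii$,
\begin{equation}\label{bkr}
s(E)=\sum_{|\mu|=n}\frac{(-\ii)^{n-\ell(\mu)}}{\mathfrak z(\mu)}\,
N_{\mu*}\big(\hG_\mu\cdot\Ch_\mu(\Psi E)\big).
\end{equation}
\end{theorem}

Thus the identification of cohomology groups used in Ruan's conjecture carries
the integral structure of the Hilbert scheme to that of the symmetric product,
and does so by the McKay equivalence. This is the form of the conjecture
proposed in \cite{Ir2}.

The two theorems concern contracted curves. The other curves do not change the
monodromy, provided that their series are rational in $q$. This rationality is
known for toric del Pezzo surfaces; we do not prove it for a general surface.

\begin{proposition}\label{prop_all}
Let $X$ be a toric del Pezzo surface, for instance $\PP^2$. Then
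Theorem~\ref{thm_main}~{\rm (i)} holds for the full small quantum connection of
$\Xn$, with all curve classes included, the continuation in $q$ being taken
coefficientwise in the remaining Novikov variables.
\end{proposition}

The proofs have three steps. In Sect.~\ref{sect_auto} we define $\Phi_{a/b}$ for
$\C^2$ by comparing two adjacent window categories of Halpern-Leistner and Sam
\cite{H-S}. We show that its kernel does not depend on the choice of
coordinates, and hence glues over any family of surfaces. In
Sect.~\ref{sect_plane} we prove Theorem~\ref{thm_main}~(i) equivariantly for
$\C^2$, by writing the solutions as Mellin-Barnes integrals. In
Sect.~\ref{sect_global} we show that a cohomological identity which makes sense
for all families of surfaces, and holds for disjoint unions of planes, holds for
every projective surface. This last step adapts the idea of Nesterov \cite{Ne3}
of separating points by the blow-ups of Fulton and MacPherson \cite{F-M}.

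The closest earlier results concern toric varieties \cite{B-H, CIJ} and the
affine plane. For $\C^2$, the connection problem at $q=-1$ was solved by
Okounkov and Pandharipande \cite{OP2} and interpreted through $\Psi$ by
Pandharipande and Tseng \cite{P-T}; we use their result as an input. A lift of
the monodromy for $\C^2$ to derived autoequivalences, through quantization in
characteristic $p$, has been announced by Bezrukavnikov and Okounkov (see
\cite{Oko}). The monodromy operators for $\C^2$ and for other quiver varieties
are studied in \cite{A-O, Smi, DGS}, and in connection with windows in
\cite{WC}. So the statement of Sect.~\ref{sect_plane} is an expected one; we
prove it because we need it for the specific functors of Sect.~\ref{sect_auto}.
The principle that windows govern the convergence of Mellin-Barnes integrals is
due to Hori and Romo \cite{H-R}, and was carried out for abelian groups in
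\cite{S-V, A-L}.

On an arbitrary surface, Krug \cite{Kru} constructed non-standard
autoequivalences of $D^b(\Xn)$ attached to collisions of $b>n/2$ points. We
expect them to be among the conjugates of our functors or their inverses, but we
do not prove this. Nor do we determine the relations among the $\Phi_{a/b}$.

\section{\bf Preliminaries}

\subsection{Families of surfaces and their Hilbert schemes}\label{subsect_fam}

By a {\it family} we mean a smooth morphism $\cX\to B$ of relative dimension $2$
between smooth quasi-projective varieties. Neither properness nor connectedness
is required. We write $\cX^k$, $\cX^{(n)}$ and $\cX^{[n]}$ for the fiber power,
the symmetric product and the Hilbert scheme relative to $B$. Put
$H=(\C^2)^{[n]}$ and $Y=(\C^2)^{(n)}$.

A {\it chart} is an \'etale $B$-morphism $f$ from an open subset of $\cX$ to
$\C^2\times B$. Let $U_f\subset\cX^{(n)}$ be the open set of cycles on whose
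support $f$ is defined and injective. The induced map $U_f\to Y\times B$ is
\'etale, and $\rho^{-1}(U_f)$ is the pullback of $H\times B$. A finite subset of
$\cX$ lies in an affine open set, on which functions can be chosen with
prescribed $1$-jets. So the sets $U_f$ cover $\cX^{(n)}$.

We call a construction {\it natural} if it commutes with base change and with
restriction to open subsets of $\cX$. The class $D$ and the Gamma class of the
relative tangent bundle are natural. By using charts, we see that so are the
subvarieties $N_\mu$ and the isospectral Hilbert scheme, and that these are flat
over $B$. The stack of $2$-pointed genus-$0$ stable maps of degree $d$ into the
fibers of $\rho$ is proper over $\cX^{(n)}$. Its virtual class relative to $B$
defines a natural operator $W_d$ on $H^*(\cX^{[n]})$, which raises degrees
by $2$.

For projective $X$, the images of the maps $N_{\mu*}$ span $H^*(\Xn)$
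\cite{Nak, Gro}.

\subsection{The quantum differential equation of $(\C^2)^{[n]}$}
\label{subsect_qde}

Let $T=(\C^*)^2$ act on $\C^2$ with tangent weights $t_1,t_2$, and put
$\hbar=t_1+t_2$. For $k\ge2$, put
\[
f_k(q)=\frac{k(-q)^k}{(-q)^k-1}-\frac{(-q)}{(-q)-1}.
\]
Let $\mathsf n_k$ be the operator on $H_T^*(H)$ which multiplies the basis
vector $N_{\mu*}(1)$ by $k$ times the number of parts of $\mu$ equal to $k$.
For small $t_1,t_2\in\C$, formula \eqref{sE} defines $s(E)$ for $E\in K_T(H)$,
and $s(E)$ is holomorphic in $t_1,t_2$.

\begin{theorem}\label{thm_OP}
The following hold $T$-equivariantly on $H$.
\begin{enumerate}
\item[{\rm (i)}] {\rm \cite[Theorem 1]{OP1}}
$M(q)=D+\hbar\sum_{k=2}^nf_k(q)\,\mathsf n_k$.
\item[{\rm (ii)}] {\rm \cite[Corollary 1]{OP1}} The vectors $M(q)^j1$, $j\ge0$,
span the cohomology over $\C(q,t_1,t_2)$.
\item[{\rm (iii)}] {\rm \cite[Theorem 4]{OP2}, \cite[Theorems 1 and 4]{P-T}}
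Formula \eqref{bkr} holds.
\end{enumerate}
\end{theorem}

The references for (iii) treat the dual equation $q\,ds'/dq=Ms'$. They express
the value at $q=-1$ of the solution attached to a fixed point through a
Macdonald polynomial, which is the character of the fiber of the dual Procesi
bundle. Formula \eqref{bkr} is obtained from this by the constancy of $(s,s')$
and the Gauss multiplication formula.

Next we recall the quotient description of $H$. Let $G=\mathrm{GL}_n$, and put
\[
V=\operatorname{End}(\C^n)^{\oplus2}\oplus\C^n\oplus(\C^n)^*,\qquad
\nu(A_1,A_2,v,v')=[A_1,A_2]+vv'.
\]
The scheme $\nu^{-1}(0)$ is a complete intersection with affine quotient $Y$
\cite{G-G}. The stack $\fM=[\nu^{-1}(0)/G]$ has two stable loci $H^\pm$ for the
characters $\det^{\pm1}$. On $H^+=H$ the vector $v$ generates $\C^n$ under
$A_1,A_2$, and on $H^-$ the covector $v'$ generates $(\C^n)^*$.

Let $G_0\subset G$ be the diagonal torus, let $\sigma_1,\ldots,\sigma_n$ be its
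weights on $\C^n$, and put $|\sigma|=\sum\sigma_i$. The letters $w,u,r$ will run
over the weights of $V$, the weights of the target of $\nu$, and the roots,
respectively:
\begin{align*}
w&:\quad \sigma_i,\quad \hbar-\sigma_i,\quad \sigma_i-\sigma_j+t_1,\quad
\sigma_i-\sigma_j+t_2,\\
u&:\quad \sigma_i-\sigma_j+\hbar,\\
r&:\quad \sigma_i-\sigma_j\quad(i\ne j).
\end{align*}
We regard an element of the representation ring $R(G\times T)$ as a function of
$\sigma$ and $t$ by evaluating its character at $x_i=e^{2\pi\ii\sigma_i}$ and
$e^{2\pi\ii t_1},e^{2\pi\ii t_2}$. The next lemma is the known mirror formula
for $H$, written in the form that we need.

\begin{lemma}\label{mirror}
For $g\in R(G\times T)$, put
$F^g(\sigma)=q^{-|\sigma|}\,g\,
\dfrac{\prod_w\Gamma(w)}{\prod_r\Gamma(r)\prod_u\Gamma(u)}$. Then
\[
(1+q)^{-n\hbar}\,\big(s(g|_H),1\big)=\frac1{n!}\sum_{d\in\Z^n}
\int_{V\git G_0}F^g(\sigma-d)\prod_ww(\sigma),
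\]
where the quotient is taken for the character $\det$ and the integrals are
$T$-equivariant.
\end{lemma}

\begin{proof}
We have $(s(E),1)=\int_H\hG\,\Ch(E)\,J(q,-1)$, where
$J(q,z)=q^{D/z}(1+O(q))$ is the small $J$-function. The quasimap $I$-function
of $\nu^{-1}(0)\git G$ satisfies
\[
I(q,z)=(1+q)^{n\hbar/z}J(q,z)
\]
by \cite{C-K, CKP}; see also \cite[Proposition 8.6]{Ne1}.

The $I$-function is computed by abelianization (cf.~\cite{Web}). Let $w\cdot d$
denote the value at $d$ of the linear part of $w$. The $\C^*$-fixed quasimaps of
splitting type $d$ form the zero locus, in a flag bundle over $V\git G$, of the
coordinates with $w\cdot d<0$ and of the components of $\nu$ with
$u\cdot d\ge0$. Put $[w]_d=\Gamma(w-w\cdot d)/\Gamma(w)$. Then the pushforward of
$I(q,-1)$ to $V\git G$ is
\[
\prod_uu\cdot\sum_{d\in\Z^n}q^{|d|-|\sigma|}\,
\frac{\prod_w[w]_d}{\prod_r[r]_d\prod_u[u]_d}.
\]
Multiply this by $g$ and by
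$\hG=\prod\Gamma(1+w)/\big(\prod\Gamma(1+r)\prod\Gamma(1+u)\big)$. Now apply
Martin's formula $\int_{V\git G}\varphi=\frac1{n!}\int_{V\git G_0}\varphi\prod_rr$
\cite{Mar, H-P}.
\end{proof}

\subsection{Window categories}

For a cocharacter $\lambda$ of $G$ with weights $\lambda_1,\ldots,\lambda_n$, put
\[
\eta(\lambda)=\frac12\sum_i|\lambda_i|+\sum_{i<j}|\lambda_i-\lambda_j|.
\]
A real number $\theta$ is a {\it wall} if $k(\theta+\frac12)\in\Z$ for some
$1\le k\le n$. The walls in $(-\frac12,\frac12)$ are the numbers
$a/b-\frac12$ with $a/b\in\fF_n$. Note that
$q_{a/b}=e^{2\pi\ii(a/b-1/2)}$.

Let $U\to Y$ be \'etale and $E\in D^b(\fM\times_YU)$. By the {\it ambient fiber}
of $E$ at a point $p$ of $\nu^{-1}(0)\times_YU$ we mean
$E_p\otimes^{\mathbf L}_{\cO_V}\C$. For $U=Y$, this is the derived fiber of the
pushforward of $E$ to $V$. Let $\cW_\theta(U)$ be the full subcategory of those
$E$ such that, for every $p$ and every $\lambda$ fixing $p$, the
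$\lambda$-weights of the ambient fiber at $p$ lie in
\begin{equation}\label{window}
\theta\sum_i\lambda_i+[-\eta(\lambda),\eta(\lambda)].
\end{equation}

\begin{theorem}[\cite{H-S, HL, Tod}]\label{thm_window}
If $\theta$ is not a wall, then both restriction functors
$\cW_\theta(U)\to D^b(H^\pm\times_YU)$ are equivalences, and $\cW_\theta(U)$
depends only on the interval between walls which contains $\theta$. The same
holds $T$-equivariantly.
\end{theorem}

This is \cite[Theorems 3.2 and 5.1]{H-S} for the symmetric representation
$V\oplus\mathfrak{gl}_n$, whose window polytope is cut out by \eqref{window}.
There the window is described by matrix factorizations on
$V\oplus\mathfrak{gl}_n$. Under Koszul duality, restricting a factorization to
$V$ corresponds to pushing $E$ forward to $V$. For the pointwise form, which is
\'etale local on $Y$, see \cite[Sect.~4.3]{HL}, \cite{Tod} and
\cite[Sect.~2]{PaT}.

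\section{\bf The autoequivalences $\Phi_{a/b}$}\label{sect_auto}

\subsection{Local kernels}

Let $\cX\to B$ be a family, let $U\to\cX^{(n)}$ be separated and \'etale, and
let $\rho:\widetilde U\to U$ be the pullback of the Hilbert-Chow map. Denote by
$U^\circ\subset U$ the locus of reduced cycles.

\begin{definition}
A {\it local kernel} over $U$ is an object $\cK$ of
$D^b(\widetilde U\times_B\widetilde U)$, supported on
$\widetilde U\times_U\widetilde U$ and having an inverse for convolution with the
same support condition, together with an isomorphism $\cK\cong\cO_\Delta$ over
$U^\circ$, called the {\it framing}. Its Fourier-Mukai functor is denoted by
$\Phi_\cK$.
\end{definition}

Local kernels can be pulled back along base changes of $B$. They can also be
pulled back along a separated \'etale map $U'\to U$. Indeed, the diagonal is
open and closed in $U'\times_UU'$, so we may take the summand of the ordinary
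pullback which is supported on $\widetilde U'\times_{U'}\widetilde U'$. Both
operations commute with convolution.

\begin{lemma}\label{rigid}
Let $\cK$ and $\cK'$ be local kernels over $U$.
\begin{enumerate}
\item[{\rm (i)}] Let $y\in U$. Assume that $\Phi_\cK(F)\cong\Phi_{\cK'}(F)$
whenever $F$ is the structure sheaf of a point of $\rho^{-1}(y)$ or of
$\rho^{-1}(y)_{\rm red}$. Then $\cK\cong\cK'$ over a neighborhood of $y$.
\item[{\rm (ii)}] If $\cK$ and $\cK'$ are isomorphic as complexes locally on
$U$, then there is a unique isomorphism $\cK\cong\cK'$ respecting the framings.
\item[{\rm (iii)}] Local kernels on the members of an open cover of $U$, which
are locally isomorphic on the overlaps, glue to a local kernel over $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $\cK'=\cO_\Delta$. For $x\in\rho^{-1}(y)$, the derived
restriction of $\cK$ to the fiber over $x$ of the first projection is a sheaf of
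length $1$. The support of $\cK$ is proper over $U$. So after shrinking $U$
around $y$, the complex $\cK$ is a flat family of sheaves of length $1$
(cf.~\cite[Lemma 3.31 and Corollary 6.14]{Huy}). Hence it is a line bundle
$\mathcal L$ on the graph of a $U$-morphism $\widetilde U\to\widetilde U$. This
morphism is the identity since $\rho$ is birational.

By assumption, $\mathcal L$ is trivial on $\rho^{-1}(y)_{\rm red}$, so
$c_1(\mathcal L)$ vanishes in the stalk $(R^2\rho_*\Z)_y$. Since $U$ has quotient
singularities, $R^1\rho_*\cO=0$. By the exponential sequence, $\mathcal L$ is
trivial on an analytic neighborhood of $\rho^{-1}(y)$. Thus $\rho_*\mathcal L$ is
invertible and $\rho^*\rho_*\mathcal L\cong\mathcal L$ over a Zariski
neighborhood of $y$. This proves (i).

(ii) Over an open subset $U'\subset U$, invertibility gives
$\operatorname{Ext}^j(\cK,\cK)\cong\operatorname{Ext}^j(\cO_\Delta,\cO_\Delta)$.
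This is zero for $j<0$, and equals $\cO(U')$ for $j=0$. Hence the negative Ext
groups from $\cK$ to $\cK'$ vanish over every open subset of $U$, and the
morphisms $\cK\to\cK'$ form a sheaf on $U$. An isomorphism over $U'$ respects the
framings up to a unit on $U'\cap U^\circ$. This unit extends to $U'$, because $U$
is normal and $U-U^\circ$ has codimension at least $2$. So locally there is
exactly one isomorphism respecting the framings, and these glue.

(iii) Take a finite subcover. Two complexes with an isomorphism on the overlap
can always be glued, so (ii) allows us to add the open sets one at a time. The
inverse kernels glue in the same way. The two convolutions are locally
$\cO_\Delta$, hence equal to $\cO_\Delta$ by (ii).
\end{proof}

\subsection{The kernels for $\C^2$}

Fix $a/b\in\fF_n$, and fix $\theta<a/b-\frac12<\theta'$ such that
$[\theta,\theta']$ contains no other wall. By Theorem~\ref{thm_window}, we have
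an autoequivalence
\begin{equation}\label{def_Phi}
\Phi_{a/b}: D^b(H^+)\xleftarrow{\ \sim\ }\cW_\theta(Y)\xrightarrow{\ \sim\ }
D^b(H^-)\xleftarrow{\ \sim\ }\cW_{\theta'}(Y)\xrightarrow{\ \sim\ }D^b(H^+).
\end{equation}
It is $T$-equivariant and linear over $Y$. By \cite[Theorem 1.2]{BFN}, it and its
inverse are given by $T$-equivariant kernels supported on $H\times_YH$. These
kernels are bounded and coherent, since the functors preserve perfect complexes
and $H\to Y$ is projective. The same $\theta,\theta'$ can be used for any number
$m\le n$ of points. We denote the resulting kernel by $\cK^{(m)}$. If $m<b$, then
$a/b-\frac12$ is not a wall for $m$, so $\cK^{(m)}=\cO_\Delta$.

\begin{lemma}\label{factor}
\begin{enumerate}
\item[{\rm (i)}] $\cK^{(m)}$ is a local kernel with a $T$-equivariant framing.
\item[{\rm (ii)}] Let $m=m_1+m_2$, and let
$U\subset(\C^2)^{(m_1)}\times(\C^2)^{(m_2)}$ be the set of pairs of cycles whose
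projections to the first coordinate axis are disjoint. Then the pullback of
$\cK^{(m)}$ to $U$ is isomorphic to $\cK^{(m_1)}\boxtimes\cK^{(m_2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We indicate the number of points by a subscript. Over $U$, the generalized
eigenspaces of $A_1$ split $\C^m$ as $\C^{m_1}\oplus\C^{m_2}$. So \'etale locally
we may replace $G$ by $\mathrm{GL}_{m_1}\times\mathrm{GL}_{m_2}$, and $V_m$ by the
locus $V'$ where $A_1$ is block diagonal with disjoint spectra. Let $\mathfrak o$
be the space of off-diagonal blocks. Since $\operatorname{ad}A_1$ is invertible
on $\mathfrak o$, the off-diagonal blocks of $\nu$ can replace those of $A_2$ as
coordinates. In this way $V'$ becomes an open subset of
$V_{m_1}\times V_{m_2}\times\mathfrak o$, and $\nu_m$ becomes
$(\nu_{m_1},\nu_{m_2},\mathrm{id}_{\mathfrak o})$.

Therefore $\fM_m$ and $\fM_{m_1}\times\fM_{m_2}$ are isomorphic over $U$. The
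stable loci correspond, and on $H^+$ the isomorphism is the union of subschemes.
The ambient fiber for $V_m$ is the ambient fiber for $V_{m_1}\times V_{m_2}$
tensored with $\bigwedge^\bullet\mathfrak o^*$. The extreme $\lambda$-weights of
$\bigwedge^\bullet\mathfrak o^*$ are
\[
\pm\sum_{i\le m_1<j}|\lambda_i-\lambda_j|
=\pm\big(\eta_m-\eta_{m_1}-\eta_{m_2}\big)(\lambda).
\]
So the window condition for $V_m$ is equivalent to the same condition for
$V_{m_1}\times V_{m_2}$, with $\eta_{m_1}+\eta_{m_2}$ in place of $\eta_m$.

(i) After a linear change of coordinates, the points of a given reduced cycle
have distinct first coordinates. Near such a cycle, the above argument replaces
$\fM_m$ by $(\fM_1)^m$. The stabilizers are then coordinate subtori of $G_0$, and
the window condition says that every coordinate of every weight lies in
$[\theta-\frac12,\theta+\frac12]$. This condition is the same for $\theta$ and
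$\theta'$. Hence $\cW_\theta(Y^\circ)=\cW_{\theta'}(Y^\circ)$, and
\eqref{def_Phi} is canonically the identity over $Y^\circ$.

(ii) An external product of objects of $\cW_\theta$ lies in $\cW_\theta(U)$, and
similarly for $\theta'$. Hence
$\Phi_{a/b}(F_1\boxtimes F_2)\cong\Phi_{a/b}F_1\boxtimes\Phi_{a/b}F_2$ over $U$.
The sheaves in Lemma~\ref{rigid}~(i) are external products, so the claim follows
from Lemma~\ref{rigid}.
\end{proof}

\subsection{The kernels for an arbitrary family}

For a chart $f$ of a family $\cX\to B$, let $\cK_f$ be the pullback of
$\cK^{(n)}$ to $U_f$.

\begin{lemma}\label{chart}
For any two charts $f$ and $g$, the kernels $\cK_f$ and $\cK_g$ are locally
isomorphic over $U_f\cap U_g$.
\end{lemma}

\begin{proof}
Let $y\in U_f\cap U_g$, and put $f_\tau=(1-\tau)f+\tau g$. Let $\Lambda\subset\C$
be the set of those $\tau$ for which $f_\tau$ is \'etale at, and injective on, the
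support of $y$. It is Zariski open and contains $0$ and $1$. In particular, it is
connected.

Fix $\tau_0\in\Lambda$. Near $(y,\tau_0)$, the family
$\cX\times\Lambda\to B\times\Lambda$ has the chart $(f_\tau)_{\tau}$ and the
constant chart $f_{\tau_0}$. Their kernels agree on the slice $\tau=\tau_0$. So
the two functors agree on the sheaves pushed forward from this slice. By
Lemma~\ref{rigid}~(i), the two kernels are isomorphic near $(y,\tau_0)$. Thus the
isomorphism class of the germ of $\cK_{f_\tau}$ at $y$ is a locally constant
function of $\tau\in\Lambda$, and hence it is constant.
\end{proof}

\begin{proposition}\label{glue}
Every family $\cX\to B$ carries a natural local kernel $\cK_\cX$ over
$\cX^{(n)}$ which restricts to $\cK_f$ on each $U_f$. Moreover:
\begin{enumerate}
\item[{\rm (i)}] on the component $\cX_1^{[n_1]}\times_B\cX_2^{[n_2]}$ of
$(\cX_1\sqcup\cX_2)^{[n]}$, it is the external product of the kernels of $\cX_1$
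and $\cX_2$;
\item[{\rm (ii)}] for the $\C^2$-bundle associated to a $T$-torsor, it is the
kernel associated to the equivariant kernel $\cK^{(n)}$;
\item[{\rm (iii)}] it is $\cO_\Delta$ over the cycles all of whose multiplicities
are less than $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
Existence follows from Lemma~\ref{chart} and Lemma~\ref{rigid}~(iii). By
Lemma~\ref{rigid}~(ii), all the other assertions are local on $\cX^{(n)}$.
Naturality holds because charts pull back to charts. For (ii), use local
trivializations as charts; the associated kernel is framed by
Lemma~\ref{factor}~(i). For (i) and (iii), use a chart whose first coordinate is
injective on the support of the given cycle, and apply Lemma~\ref{factor}~(ii).
\end{proof}

For a projective surface $X$, we define $\Phi_{a/b}=\Phi_{\cK_X}$. It is an
autoequivalence of $D^b(\Xn)$, and it satisfies Theorem~\ref{thm_main}~(ii).

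\section{\bf The monodromy for $(\C^2)^{[n]}$}\label{sect_plane}

In this section $t_1,t_2$ are positive real numbers with $\hbar<1/(5n)$. All
functions of $q$ are regarded as functions of $\log q$.

\subsection{Mellin-Barnes integrals and their residues}

Consider the following directed graph on the vertices $0,1,\ldots,n$, in which
each edge $e$ carries a parameter $c_e$. For $i\ge1$, there is an edge $0\to i$
with parameter $0$ and an edge $i\to0$ with parameter $\hbar$. For distinct
$i,j\ge1$, there are three edges $j\to i$ with parameters $t_1,t_2$ and
$1-\hbar$; we call the last one {\it long}. For an edge $e$ from $j$ to $i$, put
$l_e=\sigma_i-\sigma_j+c_e$, where $\sigma_0=0$. The $l_e$ are exactly the
non-constant functions among the $w$ and the $1-u$.

For a Laurent polynomial $P$ in the variables $x_i=e^{2\pi\ii\sigma_i}$, put
\[
F_P(\sigma)=q^{-|\sigma|}\,P\,\frac{\prod_e\Gamma(l_e)}{\prod_r\Gamma(r)},\qquad
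Z(P)=\frac1{(2\pi\ii)^n}\int_{\operatorname{Re}\sigma_i=\hbar/2}
F_P(\sigma)\,d\sigma .
\]
The integral converges only for certain $P$, but the residues of $F_P$ make sense
for all $P$. Since $1/(\Gamma(r)\Gamma(-r))=-r\sin(\pi r)/\pi$, they even make
sense if $P$ has simple poles along the divisors $x_i=x_j$.

To separate the poles, we let $c=(c_e)$ vary near its actual value $c^0$. By a
{\it tree} we mean a spanning tree whose edges are directed away from $0$. Let
$d\in\Z^n$ and $d_0=0$. An edge $j\to i$ is {\it $d$-active} if $d_i\ge d_j$, the
inequality being strict for a long edge. This says that $\Gamma(l_e)$ has a pole
near $\sigma=-d$. For generic $c$, a tree of $d$-active edges determines a point
near $-d$ at which the $n$ functions $\Gamma(l_e)$ of the tree, and no others,
have poles. Let $R_d(P)$ be the sum of the residues of $F_P$ at these points. It
vanishes unless all $d_i\ge0$. Put
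\[
\Sigma^+(P)=\sum_dR_d(P).
\]

The edges come in opposite pairs, and we shall use the following consequence of
Stirling's formula and the reflection formula. For bounded $c',c''$, and for $z$
at a fixed positive distance from the poles,
\begin{equation}\label{stirling}
|\Gamma(z+c')\Gamma(-z+c'')|\le C(1+|z|)^Ce^{-\pi|\operatorname{Im}z|}.
\end{equation}
Likewise, the residues of this product grow at most polynomially.

\begin{lemma}\label{holom}
On a polydisc around $c^0$ which is independent of $d$, the function $R_d(P)$ is
holomorphic in $c$. For $|q|<1$, the series $\Sigma^+(P)$ converges uniformly on
this polydisc, and locally uniformly in $\log q$.
\end{lemma}

\begin{proof}
In the variable $\xi=\sigma+d$, we have
\[
F_P=h(\xi)\Big/\prod_{e:\,j\to i\ \ d\text{-active}}(\xi_i-\xi_j+\epsilon_e),
\]
where $h$ is holomorphic for $|\xi_i|<1/4$, and $\epsilon_e$ is $c_e-1$ for long
edges and $c_e$ otherwise. Take the vector space with one coordinate for each
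$d$-active edge, and form its quotient by $G_0$ for the character $\det$. This is
a smooth toric variety whose fixed points are the trees. By the localization
formula, $R_d(P)$ is the equivariant integral of $h$ over it, with parameters
$\epsilon_e$.

The variety is projective over the affine quotient, whose functions are generated
by the directed cycles of $d$-active edges. Along such a cycle $d$ is constant,
so the cycle has no long edge. Hence $\sum\epsilon_e$ over the cycle has positive
real part for $c$ near $c^0$. The vector field defined by $\epsilon$ therefore has
compact zero locus. Localizing to this zero locus shows that the integral is
holomorphic in $c$.

The individual residues are singular only on the hyperplanes $\sum\pm c_e\in\Z$,
the sum being over an undirected cycle of the graph. Choose the radii of the
polydisc small and of very different sizes. Then its distinguished boundary
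misses these hyperplanes. There, \eqref{stirling} gives
$|R_d(P)|\le C(1+|d|)^C|q|^{|d|}$, and the maximum principle extends this bound to
the polydisc.
\end{proof}

\begin{lemma}\label{shift}
Assume that $\theta$ is not a wall, and that $\langle\lambda,\chi\rangle$ lies in
\eqref{window} for every exponent $\chi$ of the Laurent polynomial $P$ and every
$\lambda\in\Z^n$. Then $Z(P)$ is holomorphic in a strip around the line
$\operatorname{Im}\log q=2\pi\theta$, and equals $\Sigma^+(P)$ in the part of the
strip where $|q|<1$.
\end{lemma}

\begin{proof}
The function $\eta$ is linear on the chambers of the arrangement of hyperplanes
$y_i=y_j$, $y_i=0$ in $\mathbb R^n$. The rays of these chambers are spanned by
the vectors $\pm\mathbf 1_I$, where $\mathbf 1_I$ is the indicator vector of a
nonempty subset $I$. If $|I|=k$, then $\eta(\pm\mathbf 1_I)\in k/2+\Z$. Since
$\theta$ is not a wall, the endpoints of \eqref{window} are not attained on these
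rays. Hence
\[
\Big|\langle y,\chi\rangle-\theta\sum y_i\Big|\le\eta(y)-\varepsilon\|y\|
\qquad(y\in\mathbb R^n)
\]
for some $\varepsilon>0$. Let $y=\operatorname{Im}\sigma$ and
$\operatorname{Im}\log q=2\pi\theta$. By \eqref{stirling}, up to a polynomial
factor, the term of $F_P$ with exponent $\chi$ is bounded away from the poles by
\begin{equation}\label{decay}
|q|^{-\operatorname{Re}|\sigma|}\exp\Big(-2\pi\Big(\langle y,\chi\rangle
-\theta\sum y_i+\eta(y)\Big)\Big)
\le|q|^{-\operatorname{Re}|\sigma|}e^{-2\pi\varepsilon\|y\|}.
\end{equation}
So $Z(P)$ is holomorphic in a strip, and continuous in $c$. By
Lemma~\ref{holom}, it suffices to prove the equality for generic real $c$.

Move all the contours to the left simultaneously. When a variable meets a pole,
the integral splits into two terms. In one of them the variable is frozen at the
pole, and in the other it moves on. In both terms, continue to move all the
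unfrozen variables simultaneously. An edge between two moving variables gives no
pole, since $\operatorname{Re}l_e=c_e>0$. An edge from a moving variable to a
frozen one, or to $0$, has its poles to the right of the contour. So the only
poles that we meet come from edges which lead from $0$, or from a frozen
variable, to a moving variable. They are met one at a time because $c$ is
generic.

Stop at $\operatorname{Re}\sigma=-N-\frac12$, where $N$ is a positive integer.
The terms in which all the variables are frozen are the residues attached to
trees. Each of them occurs exactly once, since its variables must be frozen in
the order of decreasing real part. Their sum is $\sum_{\max d_i\le N}R_d(P)$. The
number of the other terms is polynomial in $N$. In each of them the frozen
variables are real, and at least one variable has real part $-N-\frac12$. By
\eqref{stirling} and \eqref{decay}, their sum is $O(N^C|q|^N)$. Now let
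$N\to\infty$.
\end{proof}

From now on $c=c^0$. Let $P^*$ be obtained from $P$ by the substitution
$\sigma_i\mapsto\hbar-\sigma_i$. This substitution preserves the contour and the
product of Gamma functions. So under the assumptions of Lemma~\ref{shift},
\begin{equation}\label{minus}
Z(P)=\Sigma^-(P)\quad\text{for }|q|>1,\qquad\text{where }\ 
\Sigma^-(P)(q)=q^{-n\hbar}\,\Sigma^+(P^*)(q^{-1}).
\end{equation}

\subsection{The series $\Sigma^\pm$ and the solutions $s(E)$}

Let $K_T(\fM)$ be the Grothendieck group of $T$-equivariant coherent sheaves on
$\fM$. For $E\in K_T(\fM)$, let $P_E\in K_{G\times T}(V)=R(G\times T)$ be the
class of its pushforward to $V$. This is the character of the ambient fiber at
the origin.

\begin{lemma}\label{unstable}
If $E$ restricts to zero in $K_T(H^\pm)$, then $\Sigma^\pm(P_E)=0$.
\end{lemma}

\begin{proof}
The map $(A_1,A_2,v,v')\mapsto(A_1^t,A_2^t,v'^t,-v^t)$ induces an automorphism of
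$\fM$ which exchanges $H^+$ and $H^-$ and sends $P_E$ to $P_E^*$. So we only
treat $H^+$.

Stratify $\fM-H^+$ by the codimension $k\ge1$ of the subspace generated by $v$.
Fix $I\subset\{1,\ldots,n\}$ with $|I|=k$. Let $V_0\subset\C^n$ be spanned by the
basis vectors outside $I$, and let $G_I\subset G$ be its stabilizer. Let
$V_I\subset V$ be the subspace where $v\in V_0$ and $A_1,A_2$ preserve $V_0$. On
$V_I$, the map $\nu$ has two diagonal blocks and one block
$\nu'\in\operatorname{Hom}(\C^n/V_0,V_0)$. The diagonal blocks cut out a scheme
$C_I$, which parametrizes solutions of $\nu=0$ on $V_0$ together with commuting
pairs on $\C^n/V_0$.

The block $\nu'$ is linear in the remaining coordinates. It is surjective when
$v$ generates $V_0$. Indeed, a functional vanishing on its image is a map
$V_0\to\C^n/V_0$ which commutes with $A_1,A_2$ and kills $v$. So the $k$-th
stratum is the quotient by $G_I$ of a vector bundle over an open subset of $C_I$.
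Its $K$-group is therefore spanned by pullbacks of equivariant sheaves on $C_I$.

Take such a sheaf on $C_I$, pull it back to $V_I$, tensor it with the Koszul
complex of $\nu'$, and push it forward along the proper map
$G\times_{G_I}V_I\to V$. We obtain a class supported on the strata of index at
least $k$, which restricts to the given class on the $k$-th stratum. Hence these
classes span the kernel of $K_T(\fM)\to K_T(H^+)$.

The weights of $V/V_I$, and the functions $1-u$ for the weights $u$ of $\nu'$,
are exactly the $l_e$ for the edges $e$ which enter $I$ from outside. So by the
Weyl character formula, the character of such a class is a sum of permutations of
\[
P=\frac{g}{\prod_{i\in I,\ j\notin I}(1-x_j/x_i)}
\prod_{e\text{ enters }I}\big(1-e^{2\pi\ii l_e}\big),
\]
where $g$ is a Laurent polynomial. Let $c$ vary in this expression as well. The
last product cancels the poles of $\Gamma(l_e)$ for all the edges entering $I$,
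and every tree contains such an edge. So $R_d(P)=0$ for generic $c$, and hence
for $c=c^0$ by Lemma~\ref{holom}.
\end{proof}

\begin{lemma}\label{identify}
For general $t_1,t_2$, there is a constant $C\ne0$ such that for all
$E\in K_T(\fM)$,
\[
\Sigma^+(P_E)=C\,(1+q)^{-n\hbar}\,\big(s(E|_H),1\big).
\]
\end{lemma}

\begin{proof}
The characters of the tautological bundle distinguish the $T$-fixed points of
$H$. So $R(G\times T)\to K_T(H)$ becomes surjective after inverting a nonzero
element of $R(T)$. By Lemma~\ref{unstable}, we may assume that
$E=g\otimes\cO_{\fM}$ with $g\in R(G\times T)$. Then
$P_E=g\prod_u(1-e^{-2\pi\ii u})$. We have
\[
(1-e^{-2\pi\ii u})\,\Gamma(1-u)=2\pi\ii\,e^{-\pi\ii u}/\Gamma(u),
\qquad\sum_uu=n^2\hbar.
\]
So $F_{P_E}=C'F^g$ for a constant $C'\ne0$, and the long edges give no poles.
For generic parameters, the sum over the remaining trees is the localization
formula on $V\git G_0$. Passing to $c=c^0$, we obtain
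\[
R_d(P_E)=C'\int_{V\git G_0}F^g(\sigma-d)\prod_ww(\sigma).
\]
The claim now follows from Lemma~\ref{mirror}.
\end{proof}

We can now determine the monodromy for the plane.

\begin{theorem}\label{thm_plane}
Let $E\in D^b_T(H)$ and $a/b\in\fF_n$. For all small complex $t_1,t_2$, the
analytic continuation of $s(E)$ along $\gamma_{a/b}$ is $s(\Phi_{a/b}E)$.
\end{theorem}

\begin{proof}
Both sides are holomorphic in $t_1,t_2$, so we may take $t_1,t_2$ real, positive
and general. Let $E_1\in\cW_\theta(Y)$ extend $E$, and let
$E_2\in\cW_{\theta'}(Y)$ extend $E_1|_{H^-}$. Then $E_2|_H=\Phi_{a/b}E$. Put
$P_j=P_{E_j}$. The window condition at the origin is the assumption of
Lemma~\ref{shift}.

In the plane of $\log q$, the loop $\gamma_{a/b}$ crosses the imaginary axis
rightwards at height $2\pi\theta$, and leftwards at height $2\pi\theta'$. By
Lemma~\ref{shift}, \eqref{minus} and Lemma~\ref{unstable}, the continuation of
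$\Sigma^+(P_1)$ along it is given successively by
\[
\Sigma^+(P_1),\quad Z(P_1),\quad\Sigma^-(P_1)=\Sigma^-(P_2),\quad Z(P_2),\quad
\Sigma^+(P_2).
\]
The factor $(1+q)^{-n\hbar}$ is single-valued for $|\operatorname{Im}\log q|<\pi$.
Let $s$ be the difference between the continuation of $s(E)$ and
$s(\Phi_{a/b}E)$. By Lemma~\ref{identify}, $(s,1)=0$.

Differentiating, we see that $s$ is orthogonal to the vectors
$(zq\frac d{dq}-M)^j1$ at $z=1$. Consider the determinant of the first
$\dim H^*(H)$ of them in a homogeneous basis. It is a homogeneous polynomial in
$z,t_1,t_2$ over $\C(q)$, and it is nonzero at $z=0$ by
Theorem~\ref{thm_OP}~(ii). So it is nonzero at $z=1$ for general $t_1,t_2$.
Hence $s=0$.
\end{proof}

\section{\bf The monodromy for an arbitrary surface}\label{sect_global}

\subsection{Natural identities}

A family with sections $p_1,\ldots,p_k$ is {\it linear} if it is a disjoint union
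of vector bundles of rank $2$ and each $p_j$ is the zero section of one of them.
The sections need not be distinct.

\begin{lemma}\label{vanish}
Let $\alpha$ assign a class in $H^*(B)$ to every family $\cX\to B$ with $k$
sections. Assume that $\alpha$ commutes with base change, is unchanged when $\cX$
is replaced by an open subset containing the sections, and vanishes on linear
families. Then $\alpha$ vanishes on the family $X\times X^k\to X^k$ with its
tautological sections.
\end{lemma}

\begin{proof}
Call sections $p_j$, $j\in J$, of a family $\cX'\to B$ {\it transverse} if the
map $B\to(\cX')^J$ is transverse to all the polydiagonals. We prove that $\alpha$
vanishes on every family $\cX'\sqcup\cX''$ in which $\cX'$ carries transverse
sections $p_j$, $j\in J$, and $\cX''$ with the other sections is linear. For
$I\subset J$ with $|I|\ge2$, let $\Delta_I\subset B$ be the locus where the $p_j$,
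$j\in I$, coincide. We use induction on $|J|$, and then on the number of nonempty
$\Delta_I$.

Suppose that all the $\Delta_I$ are empty. The deformation of $\cX'$ to the
normal cone of the union of its sections is a family over $B\times\C$, which
connects the given family to a linear one. So $\alpha=0$ by homotopy invariance.

Otherwise, let $I$ be maximal with $Z=\Delta_I\ne\emptyset$. Then $Z$ is smooth.
Let $\tau: B'\to\C$ be the deformation of $B$ to the normal cone of $Z$, with its
usual $\C^*$-action. It contains $Z\times\C$ as a closed subvariety, and its
fixed locus is $Z\times0$. The action is free on the two open sets
\[
B_+=\{\tau\ne0\}=B\times\C^*,\qquad B_-=B'-Z\times\C,
\]
and the quotients are $B$ and the blow-up of $B$ along $Z$.

Fix $i\in I$. Blow up $\cX'\times_BB'$ along $p_i(\{\tau=0\})$, and keep the open
subset which is smooth over $B'$. Together with the pullback of $\cX''$, this is
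a $\C^*$-equivariant family over $B'$. Over $B_+$ it is the pullback of the
original family. Over $\tau=0$, the surface $\cX'$ has been replaced by the
disjoint union of $\cX'-p_i$ and the tangent plane at $p_i$. The sections indexed
by $I$ lift to the blow-up. The other sections miss its center, by the maximality
of $I$.

The lifted sections are again transverse. To see this, take relative coordinates
on $\cX'$ centered at $p_i$, and let $y_j\in\C^2$ be the position of $p_j$ for
$j\in I-\{i\}$. Near a point of $Z$, the $y_j$ and the relative positions of the
other colliding sections are part of a coordinate system on $B$. Coordinates on
$B'$ are obtained by adding $\tau$ and replacing $y_j$ by $y_j/\tau$, and
$y_j/\tau$ is the position of the lifted section. This also shows that the new
locus $\Delta_I$ is $Z\times\C$.

Applying $\alpha$ to finite-dimensional approximations of the Borel construction,
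we obtain in each degree a class $\alpha'\in H^*_{\C^*}(B')$. Over $B_-$, the
family descends to the quotient. There $\Delta_I$ has become empty, and no empty
$\Delta_{I'}$ has become nonempty. So $\alpha'|_{B_-}=0$ by induction. Thus
$\alpha'$ is the pushforward of a class
$\alpha''\in H^*_{\C^*}(Z\times\C)=H^*_{\C^*}(Z)$.

Over $Z\times0$, the sections indexed by $I$ are the zero section of a vector
bundle, and those indexed by $J-I$ are transverse. So $\alpha'|_{Z\times0}=0$ by
induction on $|J|$. This restriction is the product of $\alpha''$ and the Euler
class of the normal bundle of $Z\times\C$. The group $\C^*$ acts on this bundle
with a nonzero weight, so the Euler class is not a zero divisor. Hence
$\alpha''=0$ and $\alpha'=0$. Restricting to $B_+$, we obtain $\alpha=0$.
\end{proof}

By a {\it model family} we mean the family over $(\PP^N)^{2m}$ associated to the
action of $T^m$ on a disjoint union of $m$ copies of $\C^2$. Its Hilbert scheme
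approximates the Borel construction, and $T^m$-equivariant classes induce classes
on it.

\begin{proposition}\label{transfer}
Let $\Theta: K(\cX^{[n]})\to H^*(\cX^{[n]})$ be a natural additive map, defined
for all families. Assume that on the model families, $\Theta$ kills the classes
induced by equivariant classes. Let $X$ be a smooth projective surface, and assume
that on the constant families $X\times B$ we have
$\Theta=(\Theta_X\otimes1)\circ\Ch$ for an operator $\Theta_X$ on $H^*(\Xn)$.
Then $\Theta_X=0$.
\end{proposition}

\begin{proof}
Let $\mu,\mu'$ be partitions of $n$ of lengths $\ell,\ell'$, and put
$k=\ell+\ell'$. Given a family, change its base to $\cX^k$. The new Hilbert scheme
contains the pullbacks of $N_\mu$ and $N_{\mu'}$ from the first $\ell$ and the
last $\ell'$ factors, and these are proper over $\cX^k$. Push
$\Theta(\cO_{N_\mu})\cap[N_{\mu'}]$ forward to $\cX^k$. By Poincar\'e duality we
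obtain a natural class in $H^*(\cX^k)$. Its pullback by $k$ sections defines a
rule $\alpha$ as in Lemma~\ref{vanish}.

We check that $\alpha$ vanishes on linear families. Pass to flag bundles, and
then to an affine bundle with affine total space. These base changes are
injective on cohomology, and afterwards all the vector bundles split into line
bundles pulled back from projective spaces. So we may assume that the family is a
model family. Then each component of $\cX^k$ is a vector bundle over $B$, and
$\Theta(\cO_{N_\mu})$ is determined by its restriction over the zero section. The
derived restriction of $\cO_{N_\mu}$ is induced by an equivariant class. Hence
$\Theta(\cO_{N_\mu})=0$, and so $\alpha=0$.

By Lemma~\ref{vanish}, our class in $H^*(X^k)$ is zero for all $\mu'$. The images
of the $N_{\mu'*}$ span $H^*(\Xn)$, so Poincar\'e duality gives
\[
(\Theta_X\otimes1)\Ch(\cO_{N_\mu})=0\quad\text{in }H^*(\Xn\times X^\ell).
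\]
Thus $\Theta_X$ kills the image of the correspondence $\Ch(\cO_{N_\mu})$. The term
of lowest degree in this correspondence is a nonzero multiple of $[N_\mu]$. By
descending induction on the degree, these images span $H^*(\Xn)$.
\end{proof}

\subsection{The solutions $s(E)$ on $\Xn$}

We first recover the shape of the formula of \cite{L-L}, without assuming that $X$
is simply connected.

\begin{lemma}\label{rational}
There are finite linear combinations $\Omega_2,\ldots,\Omega_n$ of the operators
$W_d$, with coefficients depending only on $n$, such that for the model families
and for all smooth projective surfaces,
\begin{equation}\label{M_general}
M(q)=D+\sum_{k=2}^nf_k(q)\,\Omega_k .
\end{equation}
\end{lemma}

\begin{proof}
The series $f_2,\ldots,f_n$ are linearly independent and have no constant term. By
Theorem~\ref{thm_OP}~(i), we can choose the coefficients so that
$\Omega_k=\hbar\,\mathsf n_k$ on $(\C^2)^{[m]}$ for all $m\le n$. The Hilbert
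scheme of a disjoint union of planes is a union of products of these spaces. By
the product formula for Gromov-Witten invariants, $W_d$ acts on a product as the
sum of the operators of the factors. So \eqref{M_general} holds for the model
families. Now apply Proposition~\ref{transfer} to the coefficient of $q^d$ in the
difference of the two sides, composed with $\Ch$.
\end{proof}

\begin{example}
Let $X=\PP^2$ and $n=3$. The function $f(d)$ which was left undetermined in
\cite{ELQ} is a matrix element of $dW_d$, and its first values are
$-27,27,54,27$. By Lemma~\ref{rational}, the first two of them already give
\[
\sum_{d\ge1}f(d)q^d=27f_3(q)=\frac{27\,q\,(2q-1)}{1-q+q^2}.
\]
The poles are $q_{1/3}$ and $q_{2/3}$. The residues of $M(q)$ there are nilpotent
and nonzero, so both monodromies have infinite order.
\end{example}

The following contains Theorem~\ref{thm_main}~(i) and Theorem~\ref{thm_ruan}.

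\begin{theorem}\label{thm_global}
Let $X$ be a smooth projective surface and $E\in D^b(\Xn)$. Then the analytic
continuation of $s(E)$ along $\gamma_{a/b}$ is $s(\Phi_{a/b}E)$, and the value of
$s(E)$ at $\log q=-\pi\ii$ is given by \eqref{bkr}.
\end{theorem}

\begin{proof}
For an arbitrary family, take \eqref{M_general} as the definition of $M(q)$, and
define $s(E)$ by \eqref{sE}. The operators $D$ and $\Omega_k$ raise degrees by
$2$. So $L(q)$, and its continuation along any path, are noncommutative power
series in $D$ and the $\Omega_k$ of which only finitely many terms act
nontrivially. Their coefficients are iterated integrals, and do not depend on the
family. Hence these operators are natural.

Fix $q$ in the slit disc. Let $\Theta(E)$ be the value at $q$ of the continuation
of $s(E)$ along $\gamma_{a/b}$, minus that of $s(\Phi_{\cK_\cX}E)$. This map is
natural by Proposition~\ref{glue}. On constant families it has the form
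$(\Theta_X\otimes1)\circ\Ch$, by the Grothendieck-Riemann-Roch theorem. For a
disjoint union of planes, the equivariant $K$-group is spanned by external
products. The operator $L(q)$, the class $\hG$ and the kernel are all compatible
with external products, the last by Proposition~\ref{glue}~(i) and (ii). Expanding
Theorem~\ref{thm_plane} in powers of $t_1,t_2$, we see that $\Theta$ kills the
equivariant classes on the model families. So $\Theta_X=0$ by
Proposition~\ref{transfer}.

For the second assertion, let $\Theta(E)$ be the difference of the two sides of
\eqref{bkr}. It is natural by subsection~\ref{subsect_fam}, and has the required
form on constant families. The right-hand side is a sum over conjugacy classes
weighted by the inverse orders of the centralizers, so it too is multiplicative
for disjoint unions. Now apply Theorem~\ref{thm_OP}~(iii) and
Proposition~\ref{transfer}.
\end{proof}

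\subsection{Independence of the $\Phi_{a/b}$}

The next lemma is Theorem~\ref{thm_main}~(iii). It holds even when the monodromy
on $H^*(\Xn)$ is trivial, as happens for K3 surfaces.

\begin{lemma}
If a word $\Phi$ in the functors $\Phi_{a/b}^{\pm1}$ is a standard autoequivalence
of $D^b(\Xn)$, then $\Phi$ is the identity, and the total exponent $m_{a/b}$ of
each $\Phi_{a/b}$ in the word is zero.
\end{lemma}

\begin{proof}
The functor $\Phi$ is the identity over the reduced cycles. So it is the twist by
$\cO(j\partial)$ for some $j\in\Z$, where $\partial$ is the exceptional divisor of
$\rho$, of class $-2D$. Take a chart which sends a point $x\in X$ to the origin,
and consider the cycle $nx$. By Lemma~\ref{rigid}~(i), the same word for $\C^2$
agrees with the twist by $\cO(j\partial)$ near the origin of $Y$. The locus where
the two kernels are locally isomorphic is open and $T$-invariant, so it is all of
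$Y$. The isomorphism of Lemma~\ref{rigid}~(ii) is unique, hence $T$-equivariant.

By Theorem~\ref{thm_plane}, the corresponding word in the equivariant monodromy
operators is $e^{-4\pi\ii jD}$. By Theorem~\ref{thm_OP}~(i), the monodromy of
$L(q)$ along $\gamma_{a/b}$ is
\[
1-2\pi\ii\,\hbar\;e^{2\pi\ii(a/b-1/2)D}\,\mathsf R_b\,e^{-2\pi\ii(a/b-1/2)D}
+O(\hbar^2),\qquad\mathsf R_b=\sum_{b|k}\mathsf n_k .
\]
Setting $\hbar=0$ gives $j=0$, so $\Phi$ is the identity. The terms of first order
in $\hbar$ then give, for $t_1=-t_2=t$,
\begin{equation}\label{relation}
\sum_{a/b\in\fF_n}m_{a/b}\;e^{2\pi\ii(a/b)D}\,\mathsf R_b\,e^{-2\pi\ii(a/b)D}=0.
\end{equation}

Fix $b$. The class $D^{b-1}$ contains $N_{\mu*}(1)$, $\mu=(b,1^{n-b})$, with a
nonzero coefficient, because $D$ joins parts with coefficients of constant sign
\cite[Theorem 1]{OP1}. So $\mathsf R_bD^{b-1}1\ne0$, while $\mathsf R_b1=0$. Thus
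$\mathsf R_b$ does not commute with $D$. In the basis of fixed points, $D$ is
diagonal with eigenvalues in $\Z t$, and $\mathsf R_b$ has a nonzero entry between
two different eigenvalues. The corresponding entry of \eqref{relation} is a linear
relation over $\C(t)$ among distinct exponential functions of $t$, one for each
element of $\fF_n$. Hence $m_{a/b}=0$ for all $a$.
\end{proof}

\subsection{Curves not contracted by the Hilbert-Chow map}

For $0\ne\beta\in H_2(X^{(n)})$, put
\[
W_\beta(q)=\sum_{\rho_*\tilde\beta=\beta}q^{D\cdot\tilde\beta}\,W_{\tilde\beta},
\]
where $W_{\tilde\beta}$ is the operator defined by the $2$-point genus-$0$
invariants of $\Xn$ in the class $\tilde\beta$. For a toric del Pezzo surface,
these series are rational functions of $q$ by \cite[Sect.~6]{Ne2} and the divisor
equation. So Proposition~\ref{prop_all} is a special case of the following.

\begin{proposition}
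Let $X$ be a smooth projective surface for which all the $W_\beta(q)$ are
rational. Then Theorem~\ref{thm_main}~{\rm (i)} holds for the full small quantum
connection of $\Xn$, coefficientwise in the Novikov variables $Q^\beta$.
\end{proposition}

\begin{proof}
The operator $L(q)$ commutes with multiplication by classes pulled back from
$X^{(n)}$. So Iritani's flat section attached to $E$ can be written as
\[
\Big(\sum_\beta Q^\beta\,U_\beta(q)\Big)\,Q^{-\mathbf h}\,s(E),\qquad U_0=1.
\]
Here the $U_\beta$ are Laurent series in $q$, and $Q^{-\mathbf h}$ is the usual
logarithmic factor for the divisor classes from $X^{(n)}$, which does not involve
$q$. Let $h$ be the pullback of an ample class on $X^{(n)}$. Flatness in the
direction of $h$ gives
\[
(h\cdot\beta)\,U_\beta+[h,U_\beta]
=-\sum_{\beta'\ne0}(h\cdot\beta')\,W_{\beta'}\,U_{\beta-\beta'} .
\]
The sum is finite, $\operatorname{ad}h$ is nilpotent, and $h\cdot\beta>0$ for
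effective $\beta\ne0$. By induction on $h\cdot\beta$, every $U_\beta$ is rational,
hence single-valued. The claim now follows from Theorem~\ref{thm_global}.
\end{proof}

\end{document}
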